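\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Que}[Thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}

\title{Slice fibered knots are homotopy-ribbon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every topologically slice fibered knot in $S^3$ is strongly homotopy-ribbon; equivalently, its closed monodromy extends over a handlebody. This settles the homotopy form of the slice-ribbon conjecture for fibered knots, and the homotopy form of a question of Agol--Ren. It also yields an algorithm to decide whether two fibered knots are topologically concordant, and shows that no fibered knot has finite order greater than $2$ in the topological concordance group. The proof uses $L^2$-duality to build a geometrically finite Kleinian group from a slice disk.
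\end{abstract}

\maketitle

\section{Introduction}
\subsection{Concordances of fibered knots}
A knot $K\subset S^3$ is \textit{topologically slice} if it bounds a locally flat disk in $B^4$. Following \cite{AR}, we write $J\le_hK$ if $J$ and $K$ are joined by a smooth concordance in a homotopy $I\times S^3$ whose exterior is obtained from that of $J$ by attaching only $1$- and $2$-handles. We call $K$ \textit{strongly homotopy-ribbon} if this holds with $J$ the unknot. Ribbon knots are strongly homotopy-ribbon, and strongly homotopy-ribbon knots are topologically slice by Freedman \cite{Fre}.

Casson--Gordon \cite{CG} showed that a fibered knot is homotopy-ribbon exactly when its closed monodromy extends over a handlebody. Their argument needs the knot group to surject onto the group of the disk, so it says nothing about an arbitrary slice disk. This gap has been a rich source of potential counterexamples to Fox's slice-ribbon conjecture \cite{Miy,Bak}. It leaves the following two questions.

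\begin{Que}[cf.\ \cite{CG}]\label{que:CG}
Is every slice fibered knot homotopy-ribbon?
\end{Que}

\begin{Que}[{\cite[Question~1.15]{AR}, for $\le_h$}]\label{que:AR}
Do two concordant fibered knots always have a common fibered upper bound with respect to $\le_h$?
\end{Que}

We show that both answers are yes, even in the topological category.

\begin{Thm}\label{thm:main}
Every topologically slice fibered knot in $S^3$ is strongly homotopy-ribbon. In particular, it is smoothly slice in a homotopy $4$-ball.
\end{Thm}

This follows from a statement about surface homeomorphisms.

\begin{Thm}\label{thm:monodromy}
Let $\phi$ be an orientation-preserving homeomorphism of a closed connected oriented surface $F$. Suppose its mapping torus bounds a compact oriented topological $4$-manifold $W$ with $H_*(W;\F_2)\cong H_*(S^1;\F_2)$, and that the fibration extends to a map $W\to S^1$. Then $\phi$ extends over a handlebody.
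\end{Thm}

Agol--Ren \cite{AR}, extending Casson--Long \cite{CL} and Miyazaki \cite{Miy}, gave an effective description of $\le_h$ on fibered knots. Theorem~\ref{thm:main} turns it into a description of concordance.

\begin{Cor}\label{cor:main}
\begin{enumerate}
\item Fibered knots $K_1,K_2$ are topologically concordant if and only if there is a fibered knot $K$ with $K_1\le_hK$ and $K_2\le_hK$.
\item There is an algorithm to decide whether two fibered knots are topologically concordant.
\item Every fibered knot is topologically concordant to exactly one $\le_h$-minimal fibered knot.
\item A fibered knot of finite order in the topological concordance group is topologically concordant to a negative amphichiral knot. In particular, its order is at most $2$.
\end{enumerate}
\end{Cor}

The smooth analogues of (3) and (4) appear in \cite[Corollary~1.14]{AR}, conditional on the slice-ribbon conjecture and, for (4), on the smooth $4$-dimensional Poincar\'e conjecture; see also \cite{Miy,Bak}. Theorem~\ref{thm:main} also shows that none of the fibered knots that Miyazaki proved not to be homotopy-ribbon is topologically slice. For cables of the figure $8$ knot, smooth non-sliceness was established by Floer-theoretic methods in \cite{DKMPS,KPT}. Our proof does not produce a ribbon disk in the standard $B^4$, so Fox's conjecture itself remains open for fibered knots.

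\subsection{A Kleinian model for the slice disk}
Let $X$ be the infinite cyclic cover of $W$, with deck transformation $t$, and let $G$ be the pro-$2$ completion of $\pi_1X$. By Milnor \cite{Mil}, $X$ has the Poincar\'e duality of a $3$-manifold with boundary $F$. The first half of the proof finds an actual $3$-manifold inside $G$.

\begin{Thm}\label{thm:model}
In the setting of Theorem~\ref{thm:monodromy}, suppose $F$ has genus at least $2$. There is a compact hyperbolizable $3$-manifold $N$, bounded by $F$ and some incompressible tori, and a homeomorphism $\Phi\colon N\to N$ extending $\phi$, such that $\pi_1F\to G$ extends to an injection $\pi_1N\to G$ that intertwines $\Phi_*$ with $t$.
\end{Thm}

Duality says that boundary values of finite-energy functions form a Lagrangian subspace, as in the work of Cochran--Orr--Teichner \cite{COT}. These functions can also be multiplied and composed. We use this to weld the lifts of $F$ into a Riemann sphere, in the spirit of the Hilbert--Koebe--Courant approach to uniformization \cite{Cou}. The construction is canonical, hence $t$-invariant. To bound the volume of the resulting Kleinian group we use invariant orders, somewhat as in Mineyev \cite{Min}, and an inequality modeled on Behrstock's \cite{Beh}.

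The second half cuts $N$ along its characteristic annuli, following Bonahon \cite{Bon}. Since $H_2(G)$ has no $t$-invariant classes, the blocks are arranged in a tree, and can be replaced one at a time by compression bodies.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the duality statements. We construct the Kleinian group in Section~\ref{sec:weld} and prove Theorem~\ref{thm:model} in Section~\ref{sec:finite}. Section~\ref{sec:blocks} studies the blocks of $N$. Theorems~\ref{thm:main} and~\ref{thm:monodromy} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}
We write $\Z_2$ and $\Q_2$ for the $2$-adic integers and numbers. A surface homeomorphism \textit{compresses} to $\phi'$ if it extends over a compression body and restricts to $\phi'$ on the interior boundary. Surfaces may be disconnected or have boundary, and spheres are capped off by balls. Extending over a union of handlebodies is the same as compressing to the empty surface.

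Fix $F,\phi,W$ as in Theorem~\ref{thm:monodromy}. Let $g$ be the genus of $F$, and assume that $\phi$ fixes the base point. By the Wang sequence, $t-1$ is surjective on the finitely generated $\F_2[t^{\pm1}]$-module $H_i(X;\F_2)$ for $i>0$. So these groups are finite and $t-1$ is invertible on them. The same holds for $H_1(F;\F_2)$.

\subsection{Duality}
Let $\Gamma$ be the image of $\pi_1X$ in $G$, and put $\Lambda=\Z_2[[G]]$. Coefficient modules over $G$ are finite $2$-groups, inverse limits of these, or rationalizations of such limits, and (co)homology is the corresponding limit. The letter $U$ normally denotes an open characteristic subgroup of $G$. If a complex $Y$ maps to $BG$, then $Y_U$ is its cover with group $G/U$, and $(G,Y)$, $(U,Y_U)$ denote mapping cone pairs. Asymptotic statements refer to $U$ shrinking to the identity. Put $\Pi=H_2(X;\Lambda)$.

\begin{Lem}\label{lem:duality}
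\begin{enumerate}
\item The homology and cohomology of $(G,X)$ vanish in degrees at most $2$. Moreover, $H_3(G,X;R)=\Pi\otimes_\Lambda R$ and $H^3(G,X;R)=\mathrm{Hom}_G(\Pi,R)$.
\item For all $j\ge0$, $t^{2^j}-1$ is invertible on the homology and cohomology of $G$ in degrees $1$ and $2$, with coefficients in $\F_2$ or $\Z_2$.
\item There is a $t$-invariant class $\mu\in H_3(X,F;\Z)$ with boundary $[F]$ such that $\cap\mu\colon H^i(X,A;R)\to H_{3-i}(X,A';R)$ is an isomorphism for all complementary subsurfaces $A,A'\subset F$.
\end{enumerate}
\end{Lem}
\begin{proof}
Every class in $H^1(X_U;\F_2)$ dies in a further cover. So (1) follows from the Cartan--Leray spectral sequence of the tower $\{X_U\}$. Part (2) follows from (1), Nakayama's lemma, and $t^{2^j}-1\equiv(t-1)^{2^j}$ mod $2$. For $R=\F_2$ and $A=\emptyset$ or $F$, part (3) is Milnor's duality theorem \cite{Mil}. A finite module has a filtration with quotients $\F_2$, so the five lemma gives the other finite cases. All these groups are finite, so we may pass to inverse limits.
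\end{proof}

In particular $G$ and its open subgroups are finitely presented pro-$2$ groups. For $R=\Z_2$ or $\F_2$, we get a surjection
\begin{equation}\label{eq:cap}
\cap\mu\colon H^1(U,A_U;R)\to H_2(U,A'_U;R).
\end{equation}
Its kernel is the image of $\Pi\cong H^1(G,F;\Lambda)$. We call the classes in this kernel \textit{spherical}.

For a representation $R$ of $U$ over a finite extension of $\Q_2$, let $L(R)$ be the image of $H^1(U;R)\to H^1(F_U;R)$. By (3) it is Poincar\'e dual to the kernel of $H_1(F_U;R)\to H_1(U;R)$, so
\begin{equation}\label{eq:lag}
L(R)^\perp=L(R^*).
\end{equation}
Suppose $R=\kappa$ is a character of finite order. The ordinary rational homology of every $X_U$ is finite-dimensional, because its mod $2$ homology is. By Milnor's theorem, the image of the ordinary cohomology $H^1(X_U;\kappa)$ also satisfies \eqref{eq:lag}. It contains $L(\kappa)$, so it equals $L(\kappa)$. Hence $L(\kappa)$ is defined over the cyclotomic field $\Q(\kappa)$, and its complex conjugate is $L(\kappa^{-1})$.

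If $g=1$, the characteristic polynomial of $\phi$ is irreducible mod $2$, so there is no invariant rational Lagrangian. Thus $g\ne1$. The case $g=0$ is trivial, and we assume $g\ge2$.

\subsection{$L^2$-cohomology}
We refer to \cite{Luck} for $L^2$-dimension and the $L^2$ de Rham theorem. We use L\"uck approximation in the following form \cite[Chapter~13]{Luck}. If a decreasing sequence of normal subgroups has trivial intersection and residually finite quotients, then the $L^2$-rank of a matrix over the rational group ring is the limit of its $L^2$-ranks over the quotients. The same then holds for ranks of maps induced on homology.

Choose $U_1\supset U_2\supset\cdots$ with trivial intersection. Let $K_k\subset U_k$ be the intersection of the kernels of all continuous unipotent representations of $U_k$ over $\Q_2$. These groups decrease to the identity. Put $\Gamma_k=\Gamma/(\Gamma\cap K_k)$ and $\Gamma_\infty=\Gamma$. For $k<\infty$, the group $\Gamma_k$ has a finite-index subgroup that is residually torsion-free nilpotent, hence bi-orderable.

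\begin{Lem}\label{lem:half}
Let $k\le\infty$, and let $Y\supset F$ be a finite complex over which $F\to B\Gamma_k$ extends. The image of $H^1(Y;\ell^2\Gamma_k)\to H^1(F;\ell^2\Gamma_k)$ has dimension at least $g-1$.
\end{Lem}
\begin{proof}
We show that the kernel on $H_1$ has at most half the dimension of $H_1(F)$. By approximation we may assume $k<\infty$, and replace $\Gamma_k$ by $\Gamma/(\Gamma\cap\ker r)$. Here $r$ is a unipotent representation of $U=U_k$ whose kernel is normal in $G$ and is killed by all homomorphisms $G\to\Z_2$. The group $Q=r(\Gamma\cap U)$ is torsion-free nilpotent, so $L^2$-dimension over $Q$ is rank over the Ore field of $\Z Q$. Every component of $F_U$ has infinite image in $Q$ by \eqref{eq:lag}, so $H_1(F_U;\Z Q)$ has rank $|\chi(F_U)|$. It suffices to show that the intersection number $x\cdot y\in\Z Q$ vanishes whenever $x,y\in H_1(F_U;\Z Q)$ die in $Y_U$.

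Let $R$ be a tensor power of $r$. A derivation from $U$ to $R$ or $R^*$ defines a unipotent representation. So it factors through $U/K_k$ and pulls back to $Y_U$. Hence, for $v\in R$ and $v'\in R^*$, the cycles $x\otimes v$ and $y\otimes v'$ are dual to elements of $L(R)$ and $L(R^*)$. By \eqref{eq:lag}, $x\cdot y$ acts as zero on $R$. The elements of $Q$ act linearly independently on the sum of all tensor powers, so $x\cdot y=0$.
\end{proof}

\section{Welding}\label{sec:weld}
Since $F$ is null-homologous in $X$, it bounds a compact connected oriented $3$-manifold $V$ that maps to $X$. Fix a complex structure on $F$. Triangulate $V$ so that each triangle of $F$ lies in the disk $|z|<1/7$ of a holomorphic chart $|z|<1$.

Let $\Delta$ be one of the groups $\Gamma_k$, $k\le\infty$, and let $\Omega\subset\hat V$ be the $\Delta$-covers of $F\subset V$. These may be disconnected. A \textit{Dirichlet function} is a locally Lipschitz function $u$ on $\hat V$ such that $du$ is square-integrable on $\hat V$ and on $\Omega$. Let $\cL$ be the closure of the space of forms $du|_\Omega$ among the $L^2$ $1$-forms on $\Omega$.

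\begin{Lem}\label{lem:lagrangian}
We have $\cL^\perp=*\cL$. The space $\cL$ does not depend on $V$ or on the complex structure, and it contains the restriction of the Whitney form of every $\ell^2$-cocycle on $\hat V$.
\end{Lem}
\begin{proof}
If $\alpha,\beta$ are closed $1$-forms that are square-integrable on $\hat V$ and on $\Omega$, then Stokes' theorem with slowly varying cutoffs gives $\int_\Omega\alpha\wedge\beta=0$. Thus $\cL\perp*\cL$. Since $\cL$ contains the differentials of compactly supported functions, it is determined by its image in the reduced $L^2$-cohomology of $\Omega$, which has dimension $2g-2$.

Apply Lemma~\ref{lem:half} to complexes $Y$ obtained by attaching more and more $2$-cells to $V$, along loops that die in $\Delta$. Their spaces of $\ell^2$-cocycles decrease to the space of exact $\ell^2$-cochains on $\hat V$. By continuity of dimension, the image of $\cL$ has dimension at least $g-1$. So $\cL^\perp=*\cL$, and the last assertion follows from Stokes' theorem again. For a second filling $V'$, the same argument applied to $V\cup_FV'$ gives a subspace of dimension $g-1$ common to both choices. The complex structure changes only the $L^2$-norm, by a bounded factor.
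\end{proof}

Let $\mathcal E$ be the space of differentials of $W^{1,2}$ functions on the Riemann sphere $\hat\C$. It also satisfies $\mathcal E^\perp=*\mathcal E$.

\begin{Thm}\label{thm:weld}
There is a partition of $\Omega$ into unions of components $\Omega_c$, called \emph{classes}, and there are injective holomorphic maps $h_c\colon\Omega_c\to\hat\C$ with images of full measure, such that $\cL=\bigoplus_ch_c^*\mathcal E$. Moreover:
\begin{enumerate}
\item The partition is the finest partition into unions of components along which $\cL$ splits, and $h_c$ is unique up to M\"obius transformations.
\item For every Dirichlet function $u$, the function $u\circ h_c^{-1}$ lies in $W^{1,2}(\hat\C)$.
\end{enumerate}
\end{Thm}
\begin{proof}
By Lemma~\ref{lem:lagrangian}, every $L^2$ form of type $(0,1)$ is the $(0,1)$-part of a unique $\alpha\in\cL\otimes\C$, and $\|\alpha\|=\sqrt2\|\alpha^{0,1}\|$. Fix $a\in\Omega$ and a coordinate $z$ centered at $a$. Let $s$ be compactly supported, smooth away from $a$, and equal to $1/z$ near $a$. Choose $\alpha$ so that $\eta_a=ds+\alpha$ has type $(1,0)$. Being closed, $\eta_a$ is holomorphic away from its double pole at $a$.

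Write $\alpha=\lim du_n$ for complex Dirichlet functions $u_n$. After adding constants, $s+u_n$ converges on the component of $a$ to a primitive $h$ of $\eta_a$. Interpolating with a fixed cutoff gives maps $h_n\colon\Omega\to\hat\C$ that equal $h$ on a disk $D$ around $a$, equal $u_n$ outside a compact set, and satisfy $dh_n\to\eta_a$ in $L^2(\Omega\setminus D)$. Along a subsequence, $h_n$ converges almost everywhere to a map $h$. On each component, $h$ is either a primitive of $\eta_a$ or identically $\infty$.

If $f$ is smooth on $\hat\C$, then $f\circ u_n$ is Dirichlet, so $d(f\circ h_n)\in\cL$. Therefore $\int_\Omega h_n^*(df\wedge df')=0$ for all smooth $f,f'$. Such forms span the exact $2$-forms, so $\int h_n^*\nu=m_n\int\nu$ for all smooth $2$-forms $\nu$ and some constant $m_n$. Take $\nu$ of total mass $1$ spread evenly over $r<|w|<2r$. For large $r$, the disk $D$ contributes $1$, and its complement contributes $O(r^{-2})$. So $m_n=1$.

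By dominated convergence, $d(f\circ h_n)\to d(f\circ h)$ in $L^2$, and $\int h^*\nu=\int\nu$. Let $\Omega_c$ be the union of the components on which $h$ is nonconstant. Almost every point of $\hat\C$ has exactly one preimage in $\Omega_c$. Since $h$ is open there, it is injective. We have $h^*\mathcal E\subset\cL$, and $h^*\mathcal E$ is maximal isotropic among forms supported on $\Omega_c$. So $\cL$ splits along $\Omega_c$, with summand $h^*\mathcal E$. This summand splits no further, because a bounded function $\lambda$ with $\int\lambda\,df\wedge df'=0$ for all $f,f'$ is constant. As $a$ varies we obtain the partition.

Suppose $h'$ is another map with the stated properties. For $b\in\Omega_c$, the differentials of $1/(h-h(b))$ and $1/(h'-h'(b))$ are both multiples of $\eta_b$, by the uniqueness of $\alpha$. Normalize $h'$ to have the same pole and principal part as $h$ at $a$, and to agree with $h$ on the component of $a$. Then $h'-h$ is locally constant. Taking $b\ne a$ in that component shows that $1/(h-h(b))-1/(h'-h(b))$ is also locally constant. So $h'=h$, proving (1).

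For (2), we may assume by truncation that $u$ is bounded. The forms $d(u\cdot f\circ h_n)\in\cL$ converge in $L^2$ to $d(u\cdot f\circ h)$. Regarding $u$ as a function defined almost everywhere on $\hat\C$, we get $\int d(uf)\wedge df'=0$ for all smooth $f,f'$. This says that the pointwise differential of $u$ is its distributional differential.
\end{proof}

Let $H_c\subset\Delta$ be the stabilizer of a class, and let $H$ be that of the class of the base point. By (1), $H_c$ acts on $\hat\C$ by M\"obius transformations, and $h_c$ is equivariant. The action on $h_c(\Omega_c)$ is free and properly discontinuous, with compact quotient $F$. So $H_c$ is a Kleinian group, and since $h_c(\Omega_c)$ has full measure, it is the whole domain of discontinuity. The group $H_c$ is nonelementary because $g\ge2$. Since $\cL$ does not depend on $V$ or on the complex structure, it is preserved by the lift of $\phi$. Hence $t(H)=H$.

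\section{Geometric finiteness}\label{sec:finite}
Write $H^{(k)}\subset\Gamma_k$ for the group just constructed, and keep the name $H$ for $H^{(\infty)}$.

\subsection{Torsion}
The following is in the spirit of Crisp's theorem \cite{Cri} on torsion in Poincar\'e duality complexes.

\begin{Prop}\label{prop:torsion}
$H$ is torsion-free.
\end{Prop}
\begin{proof}
We first claim that a continuous derivation $d\colon G\to\Lambda$ vanishing on $\pi_1F$ vanishes on $H$. Suppose $d(x)\ne0$ with $x\in H$. Divide $d(x)$ by the largest possible power of $2$. For some open normal $U_0$, the result has odd mass on a coset of $U_0$, and so its translates by $U_0/U$ are independent in $\F_2[G/U]$. Therefore the right multiples of $d(x)$ span a subspace of $\Q_2[G/U]$ of dimension at least $|G:U|/|G:U_0|$.

The right multiples of $d$ give cocycles vanishing on $F$, on each complex $Y$ in the proof of Lemma~\ref{lem:lagrangian}. By approximation, evaluation at $x$ has rank at least $1/|G:U_0|$ on the $\ell^2$-cocycles of $Y$ that vanish on $F$. Letting $Y$ grow, we find a Dirichlet function that is locally constant on $\Omega$ but nonconstant on some class. This contradicts Theorem~\ref{thm:weld}(2).

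If $H$ has torsion, it has a subgroup $C$ of order $2$. Let $\Z_2^-$ be the sign module of $C$, and let $\Lambda^-\subset\Lambda$ be the induced module. By Lemma~\ref{lem:duality}, the generator of $H_2(G;\Lambda^-)=H_2(C;\Z_2^-)=\Z/2$ equals $d\cap\mu$ for some $d\in H^1(G,F;\Lambda^-)$. By the claim, $d$ vanishes on $C$.

Choose an open subgroup $U\supset C$, not necessarily normal, with a character $\epsilon\in H^1(U;\F_2)$ that is nontrivial on $C$. Then $d$ projects to a class in $H^1(U,F_U;\Z_2^\epsilon)$. Its reduction $w$ mod $2$ vanishes on $C$, and $w\cap\mu$ is the image of the generator of $H_2(C;\F_2)$. Thus $\langle w^3,\mu\rangle=0$ and $\langle\epsilon^2w,\mu\rangle=1$. But $w$ lifts to twisted integer coefficients, so $w^2=\epsilon w$ and $w^3=\epsilon^2w$, a contradiction.
\end{proof}

\subsection{A volume bound}
Let $n$ be the number of tetrahedra of $V$, and let $v_3$ be the volume of the regular ideal tetrahedron.

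\begin{Prop}\label{prop:volume}
For $k<\infty$, the convex core of $H^{(k)}$ has volume at most $v_3n$.
\end{Prop}
\begin{proof}
Each class lies in one component of $\hat V$, so we may replace $\Delta=\Gamma_k$ by the image of $\pi_1V$ and assume that $\hat V$ is connected. Let $\Delta'$ be a bi-ordered normal subgroup of finite index. Call a set of edges \textit{small} if it lies in the translates of a finite set by a well-ordered subset of $\Delta'$. Let $\cZ$ be the space of real functions $u$ on the vertices of $\hat V$ such that $du$ has small support. It is a $\Delta'$-invariant algebra under pointwise multiplication.

\textbf{Step 1}: Comparison of ranks.

Let $A$ be the free abelian group with a generator $x_c$ for each class, and let $\mathbb K$ be the fraction field of $\R[A]$. The group $A\rtimes\Delta'$ is locally indicable. By \cite{JL}, $L^2$-rank over it is rank over a Hughes-free division ring. This ring is also a Hughes-free division ring of fractions of the crossed product $\mathbb K*\Delta'$, so by \cite{Hug} it embeds in the Malcev--Neumann ring $\mathbb K((\Delta'))$. Thus the $L^2$-rank of a matrix over $\Z[A\rtimes\Delta']$ equals its rank over $\mathbb K((\Delta'))$.

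In particular, $L^2$-ranks are integers, so the cocycle spaces of the complexes $Y$ stabilize. Hence a single matrix over $\Z\Delta'$ has the exact $\ell^2$-cochains as its kernel over $\ell^2\Delta'$, and has $d\cZ$ as its kernel over $\R((\Delta'))$. Any matrix has the same rank on these two kernels.

\textbf{Step 2}: Splitting.

Let $E_0$ be the set of edges of $\Omega$. Let $E$ consist of $E_0$ and finitely many $\Delta'$-orbits of pairs of vertices lying in a common class. Write $d_Eu$ for the differences of $u$ along $E$. Let $L_E\subset\ell^2(E)$ be the closure of the vectors $d_Eu$ with $u$ piecewise linear and Dirichlet. Let $L_E'$ be the space of all $d_Eu\in\ell^2(E)$ with $u$ piecewise linear on $\Omega$ and in $W^{1,2}(\hat\C)$ on each class.

By the Poincar\'e inequality on $\hat\C$, the space $L_E'$ is closed and restricts injectively to $E_0$. It contains $L_E$ by Theorem~\ref{thm:weld}(2). Its restriction consists of cocycles whose Whitney forms lie in $\cL$, and the space of all such cocycles is $L_{E_0}$, by the proof of Lemma~\ref{lem:lagrangian}. Comparing dimensions gives $L_E=L_E'$ and $\dim L_E=\dim L_{E_0}$. In particular $L_E$ splits along the classes.

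Multiplication by $x_c$ over $\Omega_c$, for all $c$ at once, is a diagonal matrix $e$ over $\Z[A\rtimes\Delta']$. The splitting implies that the image of $d_E$ is $e$-invariant, which is a condition on ranks. By Step 1, for $u\in\cZ$ we have $e\,d_Eu=d_Eu'$ for some $\mathbb K$-valued $u'$ with $du'$ of small support. Apply a real linear functional on $\mathbb K$ sending $x_c$ to $1$ and the other generators to $0$. This shows that $d_E\cZ$ is preserved by cutting off to a class. By Step 1 again, $d_E\cZ\to d_{E_0}\cZ$ is injective. Since $E$ was arbitrary, we conclude:
\begin{equation}\label{eq:constant}
\text{if $u\in\cZ$ and $du=0$ on $\Omega_c$, then $u$ is constant on $\Omega_c$.}
\end{equation}

\textbf{Step 3}: A tetrahedron is seen by at most one class.

By linear algebra over $\R((\Delta'))$, there is a $\Delta'$-invariant set $S$ of interior edges such that $\cZ_S=\{u\in\cZ:du|_S=0\}$ maps onto $d_{E_0}\cZ$ with kernel the constants. Let $\cZ_c\subset\cZ_S$ consist of the functions with $du=0$ on $\Omega\setminus\Omega_c$. For $u\in\cZ$, Step 2 provides $u_c\in\cZ_c$ with $du_c=du$ on $\Omega_c$. By \eqref{eq:constant}, $u-u_c$ is constant on $\Omega_c$. The supports of the $du_c$, over all $c$, lie in one small set, because the inverse of the restriction map is a matrix over $\R((\Delta'))$.

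Write $x\sim_cx'$ if all functions in $\cZ_c$ agree at the vertices $x,x'$. Taking $u$ finitely supported shows that distinct vertices of $\Omega_c$ are inequivalent. By \eqref{eq:constant}, the vertices of any other class are all equivalent.

Let $c\ne c'$. Take $u\in\cZ_c$ vanishing on $\Omega_{c'}$ and $u'\in\cZ_{c'}$ vanishing on $\Omega_c$. Then $uu'\in\cZ_S$ has zero differential on $\Omega$, so $uu'=0$. Hence every vertex $x$ satisfies $x\sim_c\Omega_{c'}$ or $x\sim_{c'}\Omega_c$. It follows that the vertices of a given triangle or tetrahedron are pairwise inequivalent for at most one class.

\textbf{Step 4}: Stabilizers are elementary.

Put $H_c'=H_c\cap\Delta'$. Suppose a finitely generated nonelementary subgroup $J\subset H_c'$ fixes the $\sim_c$-class of a vertex $x$. Fix a vertex $y\in\Omega_c$. For $u\in\cZ$ and $p\in\Delta'$, put $v(p)=u_{pc}(py)-u_{pc}(px)$. This function has well-ordered support, and $u(pjy)-u(py)=v(pj)-v(p)$ for $j\in J$. Thus every cocycle in $d\cZ$ restricts to a coboundary on $J$.

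Let $E$ contain the orbits of the pairs $(y,jy)$ for the generators $j$ of $J$. By Step 1, every $d_Eu\in L_E$ restricts on $Jy$ to a limit of $\ell^2$-coboundaries. Since $J$ is nonamenable, $j\mapsto u(jy)$ differs from a constant by an element of $\ell^2(J)$.

Now take a smooth $f$ on $\hat\C$ that is nonconstant on the limit set of $J$. Let $u$ be piecewise linear, equal to $f\circ h_c$ at the vertices of $\Omega_c$, and zero on the other classes. The squared derivatives of the elements of $H_c$ are summable on the domain of discontinuity. So $d_Eu\in\ell^2(E)$, and $u\circ h_c^{-1}-f$ is a $W^{1,2}$-limit of functions compactly supported in that domain. Thus $d_Eu\in L_E'=L_E$, but $u(jy)$ has no limit as $j\to\infty$. This is a contradiction.

\textbf{Step 5}: Volume.

A torsion-free elementary group fixes a point of $\hat\C$. So there is an $H_c'$-equivariant map $p$ from the vertices of $\hat V$ to $\hat\C$ that extends $h_c$ and is constant on $\sim_c$-classes. Send each simplex $\sigma$ to the ideal simplex $p(\sigma)$. Let $\delta$ be the signed number of tetrahedra $p(\sigma)$ containing a point of $\HH^3$. Let $n_c$ be the number of $H_c'$-orbits of tetrahedra with pairwise inequivalent vertices. The integral of $|\delta|$ over $\HH^3/H_c'$ is at most $v_3n_c$. Only finitely many orbits of faces are nondegenerate, and the interior ones cancel. So the boundary of $\delta$, as a current, is the sum of the triangles $p(\sigma)$ with $\sigma\subset\Omega_c$.

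By Koebe's theorems and our choice of triangulation, each such $h_c(\sigma)$ lies in a round disk compactly contained in $h_c(\Omega_c)$; choose these disks equivariantly. In the Klein model, the straight homotopy from $h_c(\sigma)$ to $p(\sigma)$ stays in the half-space over this disk. These half-spaces are locally finite and miss the convex hull of the limit set. Let $\delta_0$ be the signed multiplicity of the homotopy, so that $\delta-\delta_0$ is constant. Near a generic point of $h_c(\Omega_c)$ we have $\delta_0=\pm1$, while $\delta=0$ there by integrability. So $|\delta|=1$ on the convex hull, and the core of $H'_c$ has volume at most $v_3n_c$.

Sum over representatives $c$ of the $\Delta'$-orbits of classes. The volumes add up to $|\Delta:\Delta'|$ times the volume of the core of $H^{(k)}$. By Step 3, the $n_c$ add up to at most $|\Delta:\Delta'|\,n$.
\end{proof}

\subsection{Passing to the limit}
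\begin{proof}[Proof of Theorem~\ref{thm:model}]
Let $\Omega$ and $\Omega_k$ be the covers for $\Gamma$ and $\Gamma_k$, and let $q_k\colon\Omega\to\Omega_k$ be the projection. Fix $a$ in the base component, and let $h,h_k$ be the corresponding welding maps, normalized to be $1/z+O(z)$ at $a$.

We claim that $h_k\circ q_k\to h$ locally uniformly on the class of $a$. Say that forms or cochains \textit{converge strongly} if their pullbacks converge locally in $L^2$ and their norms converge. Let $P_k$ be the orthogonal projection onto the $\ell^2$-cocycles of the $\Gamma_k$-cover of $V$. By L\"uck approximation, for a finitely supported cochain $\beta$, the vector $P_k\beta$ is approximated by a polynomial in the Laplacian applied to $\beta$, uniformly for large $k$. So $P_k\beta\to P_\infty\beta$ strongly.

By Lemma~\ref{lem:lagrangian}, the form $\alpha$ in the proof of Theorem~\ref{thm:weld} is therefore within $\varepsilon$ of a strong limit of forms $\alpha_k'\in\cL_k\otimes\C$. The $(0,1)$-part of $ds+\alpha_k'$ eventually has norm at most $2\varepsilon$, so $\alpha_k'$ is within $3\varepsilon$ of the solution $\alpha_k$ on $\Omega_k$. Hence the forms $\eta_a$ converge locally uniformly. The same holds for $\eta_b$, with $b$ another point of the base component. The ratio $\eta_a/\eta_b$ is a constant multiple of $(h-h(b))^2$, and similarly for $h_k$. This fixes the constants of integration on every component of the class, and the claim follows.

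So each $x\in H$ has image in $H^{(k)}$ for large $k$, and the corresponding M\"obius transformations converge to $x$. Conversely, suppose elements $x_k\in H^{(k)}$ converge to a M\"obius transformation $m$. As $h$ has image of full measure, there are $y,y'$ with $m(h(y))=h(y')$. By Hurwitz's theorem and the injectivity of $h_k$, there are $y_k'\to y'$ with $q_ky_k'=x_kq_ky$. All the $y_k'$ lie over the same point of $F$ as $y$. So for large $k$ we have $y_k'=y'=xy$ for some $x\in H$, and $x_k$ is the image of $x$.

It follows that a compact set in the interior of the convex hull of $H$ which embeds in $\HH^3/H$ also embeds in the convex core of $H^{(k)}$ for large $k$. By Proposition~\ref{prop:volume}, the core of $H$ has finite volume. The conformal boundary is compact, so a uniform neighborhood of the core also has finite volume. Since $H$ is torsion-free, it is geometrically finite \cite{Bow}, and it has no rank one cusps because its conformal boundary is compact. Truncating the cusps of the Kleinian manifold gives $N$.

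The automorphism $t$ of $H=\pi_1N$ is compatible with $\phi$, and permutes the conjugacy classes of cusp subgroups. So it is induced by a self-map of $N$ that restricts to a homeomorphism of $\partial N$ extending $\phi$. By Waldhausen's theorem \cite[Theorem~13.6]{Hem}, this map is homotopic rel boundary to a homeomorphism $\Phi$.
\end{proof}

\section{Walls and blocks}\label{sec:blocks}
\subsection{The decomposition}
After an isotopy, $\Phi$ preserves the characteristic compression body $C$ of $F$ in $N$ \cite{Bon}. It suffices to show that the restriction of $\Phi$ to the interior boundary of $C$ compresses to the empty surface. Gluing the mapping torus of $C$ to $W$ changes $X$ by attaching $2$-cells along curves that are trivial in $G$, and some $3$-cells. So $G$ is unchanged, and Lemma~\ref{lem:duality} and its consequences hold for the new $X$ and its boundary.

From now on, $N$ denotes the complement of $C$, $F$ denotes the interior boundary of $C$, and $t$ also denotes $\Phi$. Thus $F$ is incompressible and may be disconnected, and the group of each component of $N$ injects in $G$. The tori of $\partial N\setminus F$ are called \textit{cusps}. The new $H_1(F;\F_2)$ is a subquotient of the old one, so $t-1$ is still invertible on it.

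We write $\tau=t^{2^j}$, where $j$ is so large that $\tau$ acts with odd order on each of the finite sets of oriented objects considered below. By Lemma~\ref{lem:duality}(2), every $\tau$-invariant $2$-cycle in $N$ vanishes in $H_2(G)$.

\begin{Lem}
No component of $F$ is a torus.
\end{Lem}
\begin{proof}
Suppose $P$ is a $\tau$-orbit of $k$ tori; $k$ is odd. Since $P$ vanishes in $H_2(G)$, the rational Lagrangian $L(1)\subset H^1(F)$ has isotropic projection to $H^1(P)$. So it meets $H^1(P)$ in an invariant subspace of dimension $k$. But $\tau^k$ acts on the cohomology of each torus with the same characteristic polynomial, which is irreducible mod $2$. So invariant rational subspaces have even dimension.
\end{proof}

By characteristic submanifold theory \cite{JS,Joh} (see also \cite{CM}), after an isotopy there is a $t$-invariant system of disjoint incompressible annuli with boundary in $F$, called \textit{walls}, which cut $N$ into \textit{blocks} of three types:
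\begin{itemize}
\item \textit{windows}: $I$-bundles over surfaces of negative Euler characteristic, which meet $F$ in their horizontal boundary;
\item \textit{rigid blocks}: acylindrical pared manifolds, with the walls and cusps as parabolic locus, on which a power of $t$ is isotopic to the identity;
\item \textit{bindings}: solid tori, or collars of cusps, which meet $F$ in parallel annuli.
\end{itemize}
Adding parallel walls, we arrange that each wall has a binding on exactly one side. The boundary circles of walls are called \textit{curves}. They cut $F$ into \textit{pieces}.

Let $c$ be a $\tau$-invariant rational function on the pieces, such that $\sum c_PP$ becomes a cycle after adding a $\tau$-invariant combination of walls. Suppose $a,b\in H^1(U)$ have dual coefficients and vanish on the lifts of the curves across which $c$ jumps. Their product vanishes on the relevant annuli, and the cycle vanishes in $H_2(G)$. So
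\begin{equation}\label{eq:split}
\sum_Pc_P\int_{P_U}a\cup b=0.
\end{equation}

\subsection{The tree of blocks}
Let $B$ be a window or a rigid block. A function $c$ on the pieces of $B$ defines a bilinear form $\omega_c$ on $H_2(B_U,(F\cap B)_U;\Q_2)$, namely $\omega_c(S,S')=\sum_Pc_P(\partial S\cdot\partial S')_{P_U}$. By \eqref{eq:cap}, each $S$ equals $a_S\cap\mu$ for some $a_S\in H^1(U;\Q_2)$, which we choose linearly in $S$. The restriction of $a_S$ to $F_U$ is dual to $\partial S$.

\begin{Lem}\label{lem:connected}
If $\omega_c$ has rank $o(|G:U|)$, then $c$ is constant on the pieces of $B$.
\end{Lem}
\begin{proof}
Since $\pi_1B$ injects in $G$, approximation shows that the corresponding form on $L^2$-homology vanishes. Let $D$ be the double of $B$ along its walls. The walls and cusps are $L^2$-acyclic. So by Mayer--Vietoris and duality, the form $\sum c_P\int_{DP}a\wedge b$ vanishes on the $L^2$-cohomology of $D$, where $DP\subset\partial D$ is the double of $P$.

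The manifold $D$ is irreducible and atoroidal. By Thurston's hyperbolization theorem \cite{Mor}, it has a geometrically finite structure with conformal boundary $\bigsqcup DP$. Smooth functions $f,f'$ on the closed ball restrict to finite-energy functions on the universal cover of $D$, again because squared derivatives are summable on the domain of discontinuity. The limit set has measure zero, so $c$ defines a bounded function on $\hat\C$ with $\int c\,df\wedge df'=0$ for all $f,f'$. Hence $c$ is constant.
\end{proof}

Let $\cD$ be the graph whose vertices and edges are the $\tau$-orbits of pieces and curves. Let $\cB$ be the graph whose vertices and edges are the $\tau$-orbits of blocks and walls.

\begin{Prop}\label{prop:tree}
\begin{enumerate}
\item $\cD$ and $\cB$ are forests. The pieces of the blocks in a component of $\cB$ form one component of $\cD$.
\item The two ends of an edge of $\cB$ cut their component of $\cD$ into a \emph{middle} and two \emph{outer branches}. The middle lies on one side of the edge, and both outer branches lie on the other.
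\item Orient each edge of $\cB$ toward its middle. For each vertex of $\cB$, its pieces and its outgoing edges form a tree.
\end{enumerate}
\end{Prop}
\begin{proof}
$\cD$ is a forest since $H_1(F;\Q)$ has no $\tau$-coinvariants. Let $A$ be an edge of $\cB$. There is a function $c$ on the vertices of $\cD$ that increases by $1$ on leaving a binding through either end of $A$, and has no other jumps. Then $\sum c_PP\pm A$ is a cycle. Applying \eqref{eq:split} to the classes $a_S$ gives $\omega_c=0$ for every window and rigid block, so $c$ is constant on these. It is also constant on bindings, since consecutive pieces of a binding are adjacent to the two ends of a wall, where $c$ jumps equally. So $c$ descends to $\cB$ and changes only across $A$. Therefore $A$ separates.

The same argument applies to the indicator function of a component of $\cD$, and (1) follows. For (2), each of the three parts lies on one side of $A$, and the side changes when we cross an end of $A$. For (3), start with the tree $\cD$, delete the outer branches of the incoming edges, and replace the middle of each outgoing edge by an edge.
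\end{proof}

\subsection{Windows}
\begin{Prop}\label{prop:product}
Every window is a product. Each $\tau$-orbit of windows has exactly one outgoing edge in $\cB$.
\end{Prop}
\begin{proof}
Suppose $B$ is a $\tau$-orbit of twisted $I$-bundles, with zero section $\Sigma$. Then $F\cap B$ is a single vertex of $\cD$. Each boundary circle of $\Sigma$ is parallel in a wall to a curve, which we choose $\tau$-equivariantly. Each $\tau$-orbit of chosen curves bounds the branch of $\cD$ that points away from $F\cap B$. So $\Sigma$ extends to a $\tau$-invariant mod $2$ cycle $z$ in $Z=F\cup B$, using only walls of $B$ and pieces outside $B$. This cycle vanishes in $H_2(G;\F_2)$.

A class $x\in H_1(\Sigma_U;\F_2)$ gives a union of vertical annuli and M\"obius bands in $B_U$. This is dual to a class $\bar x\in H^1(Z_U;\F_2)$ that vanishes outside the interior of $B_U$ and its horizontal boundary. By \eqref{eq:cap}, choose $a_x\in H^1(U;\F_2)$, linearly in $x$, with the same restriction to $F_U$ as $\bar x$. The difference $a_x|_{Z_U}-\bar x$ comes from $H^1(Z_U,F_U;\F_2)$, whose dimension is $|\pi_0B_U|=o(|G:U|)$. If the difference vanishes for $x$ and $y$, then $0=\langle a_x\cup a_y,z_U\rangle=x\cdot y$.

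But $\Sigma_U$ has only $o(|G:U|)$ boundary circles, because curves have infinite order in $G$. So its intersection form has rank $(|\chi(\Sigma)|-o(1))|G:U|$, a contradiction. The second assertion now follows from Proposition~\ref{prop:tree}(3), as the top and the bottom of a window lie in different $\tau$-orbits.
\end{proof}

We regard a $t$-orbit $v$ of blocks as a submanifold of $N$, and put $P_v=F\cap v$. For a $t$-orbit $w$ of windows, let $Y_w$ be the union of $F\setminus\mathrm{int}\,P_w$ and all the walls of $N$. The next proposition provides a class that records linking with the $I$-fibers of $w$.

\begin{Prop}\label{prop:zeta}
\begin{enumerate}
\item For each window $B\subset w$ there is a $\tau$-invariant $\zeta_B\in H^1(Y_w;\Z_2)$ such that, for every union $R$ of pieces, $\zeta_B(\partial R)$ is the number of tops minus the number of bottoms of the $\tau$-orbit of $B$ lying in $R$.
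\item There is a $t$-invariant $\zeta_w\in H^1(Y_w;\F_2)$ such that $\zeta_w(\partial R)$ is the number of components of $P_w$ in $R$, mod $2$.
\end{enumerate}
\end{Prop}
\begin{proof}
We use the following fact. A pro-$2$ group acting on a profinite set without finite orbits preserves no nonzero $\Z_2$-valued measure, since all orbits in a large finite quotient have size divisible by a large power of $2$.

Put $F^\flat=F\setminus\mathrm{int}\,P_w$. Since $H_1(X;\Lambda)=0$, Lemma~\ref{lem:duality}(3) identifies $H^2(X,F^\flat;\Lambda)$ with the kernel of $H_0(P_w;\Lambda)\to\Z_2$. The top minus the bottom of a lift of $B$ defines an element $\mathfrak a$ of this group. It is fixed by the stabilizer $\pi\cong\pi_1B$ of the lift, acting through the other side of $\Lambda$. The obstruction to $\mathfrak a$ coming from $H^2(G,F^\flat;\Lambda)$ is a $\pi$-fixed element of $\mathrm{Hom}_G(\Pi,\Lambda)$, hence zero. So we may regard $\mathfrak a$ as a $\pi$-fixed class in $H^2(G,F^\flat;\Lambda)$.

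Let $A$ be a wall, and let $C\subset G$ be the closed subgroup generated by its core. Then $H^1(A,\partial A;\Lambda)=\Lambda^C=0$ and $H^2(A,\partial A;\Lambda)=\Z_2[[C\backslash G]]$. The latter has no nonzero $\pi$-fixed element, because $\pi$ is not virtually abelian. So $\mathfrak a$ lifts uniquely to $H^2(G,Y_w;\Lambda)$. Let $\mathfrak a_B\in H^2(G,Y_w;\Z_2)$ be its image under the augmentation.

The class $\mathfrak a_B$ is $1$ on the top of $B$, $-1$ on its bottom, and $0$ on the other pieces. It depends only on $B$ and the choice of top, so it is natural under $t$. By Lemma~\ref{lem:duality}(2), the coboundary $H^1(Y_w)\to H^2(G,Y_w)$ is an isomorphism on $\tau$-invariants, and also on $t$-invariants. Apply this to the sum of the classes $\mathfrak a_B$ over a $\tau$-orbit, and to their sum mod $2$ over the $t$-orbit.
\end{proof}

\subsection{Bindings}
\begin{Prop}\label{prop:twist}
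On the boundary torus of a binding that meets $F$, the first return map of $t$ has finite order up to isotopy.
\end{Prop}
\begin{proof}
For a solid torus, the return map preserves both the meridian and the slope of the walls, so the claim is clear. Suppose the binding is a collar of a cusp and the return map has infinite order. Then a power of $\tau$ acts on the cusp as a nontrivial Dehn twist along the slope of a curve $\gamma$ of the binding. Let $c$ be a function on the vertices of $\cD$ that jumps by $1$ across the $\tau$-orbit of $\gamma$, and nowhere else. We show that $c$ is constant on every window and rigid block. This is a contradiction: the jumps of $c$ around the binding would then add up to zero, whereas they all have the same sign.

For a window $B$, the class $\zeta_B$ restricts to an invariant class on the boundary torus of the binding. So $\zeta_B(\gamma)=0$. By Proposition~\ref{prop:zeta}(1), $c$ agrees on the top and the bottom of $B$.

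Let $B$ be rigid, and let $T$ be the $\tau$-orbit of the cusp. Adding annuli from the orbit of $\gamma$ to $T$ turns $\sum c_PP$ into a $\tau$-invariant class $z\in H_2(G,T;\Q_2)$. The boundary map to $H_1(T;\Q_2)$ is an isomorphism on generalized $1$-eigenspaces of $\tau$, by Lemma~\ref{lem:duality}(2). In $H_1(T)$, this eigenspace is a Jordan block of size $2$ whose fixed line is spanned by $\partial z$. So there is $z'$ with $(\tau^m-1)z'=mz$ for all $m$.

Since $\tau$ twists the cusp nontrivially and $\gamma$ has infinite order, the closure of the cusp group in $G$ has rank $2$. So $H^1(T;\Lambda)=0$, and every spherical class $b\in H^1(U)$ comes from $H^1(G,T;\Lambda)$. As $H_1(G;\Lambda)=0$, we get $\langle b\cup a,z'\rangle=0$ for all $a\in H^1(U)$ vanishing on $T_U$.

The classes $S$ for which $a_S$ vanishes on $T_U$ form a subspace of codimension $o(|G:U|)$. Choose $m>0$ so that $\tau^m$ acts trivially on $H_2(B_U,(F\cap B)_U)$. Then $\tau^{-m}a_S-a_S$ is spherical. For $S,S'$ in the subspace we obtain
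\[
m\,\omega_c(S,S')=\pm\langle a_S\cup a_{S'},(\tau^m-1)z'\rangle=0.
\]
By Lemma~\ref{lem:connected}, $c$ is constant on $B$.
\end{proof}

\subsection{Cone points}
For a $t$-orbit $v$ of blocks, let $M_v$ be the mapping torus of $t$ on the closed surface formed by $P_v$ and the walls of $v$. It is connected by Proposition~\ref{prop:tree}(3). Let $\xi\in H^1(M_v;\Z)$ be the class of the fibration.

Suppose $v$ does not consist of windows. The monodromy has finite order, so $M_v$ has a Seifert fibration, transverse to the surface fibers, in which the walls are vertical. Let $\mathfrak h$ be the regular fiber, oriented so that $n_v=\xi(\mathfrak h)>0$. Reducing $\xi$ mod $n_v$ gives a homomorphism $\vartheta$ from the group of the base orbifold to $\Z/n_v$. On a small loop around a cone point, the order of $\vartheta$ is the order of the cone point. For bindings, all cone points have order $2$.

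\begin{Lem}\label{lem:signature}
Let a finite abelian group $A$ act on a closed oriented surface, preserving orientation and freely away from a finite set. Suppose it preserves a Lagrangian in the real first cohomology. If $x\in A$ and $2x\ne0$, then $x$ and $-x$ occur equally often as monodromies of branch points.
\end{Lem}
\begin{proof}
This is a standard use of the $G$-signature theorem \cite{AB,EE}. Let $n_x$ be the number of branch points with monodromy $x$. Suppose $n_x\ne n_{-x}$, with $x$ of maximal order $m$ among such elements. The signature of $x$ vanishes. The fixed points of $x$ with larger stabilizers cancel in the signature formula, which leaves
\[
\sum(n_y-n_{-y})\cot(\pi a/m)=0.
\]
Here $a$ runs over the integers prime to $m$ with $0<a<m/2$, and $y\in\langle x\rangle$ is defined by $ay=x$. These cotangents are linearly independent over $\Q$ \cite{Oka}, a contradiction.
\end{proof}

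\begin{Prop}\label{prop:cone}
Let $v$ be a $t$-orbit of rigid blocks. Let $\zeta\in H^1(M_v;\F_2)$ be either zero, or the restriction of an extension of some $\zeta_w$ to the mapping torus of $Y_w$. Assume $\zeta(\mathfrak h)=0$. Then the cone points of order greater than $2$ can be paired so that $(\vartheta,\zeta)$ takes opposite values on the loops around the two points of each pair.
\end{Prop}
\begin{proof}
Isotope $t$ to be periodic on $P=P_v$. The class $\zeta$ defines a $t$-equivariant local system $\chi$ on $P$ with monodromy $\pm1$. Let $E(\chi)$ be the image of $H^1(P,\partial P;\chi)\to H^1(P;\chi)$, and define $E_U(\chi)$ in the same way using $P_U$. We will show that $E(1)$ and $E(\chi)$ contain $t$-invariant real Lagrangians.

Granting this, apply Lemma~\ref{lem:signature} to the action of $\Z/n_v\times\Z/2$ on the double cover of $P$ defined by $\chi$, with its boundary capped off. The branch points coming from boundary circles either have order at most $2$, or are matched by the walls in pairs with opposite monodromy. The proposition follows.

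\textbf{Step 1}: Lagrangians on $P_U$.

Let $\kappa$ be a character of $U$ of finite order, together with an isomorphism $\kappa|_{P_U}\cong\chi$. Let $L_P(\kappa)\subset E_U(\chi)$ be the image of $H^1(U,(F\setminus\mathrm{int}\,P)_U;\kappa)$. Take the symplectic reduction of \eqref{eq:lag} along $\partial P_U$. By \eqref{eq:split}, with $c$ the indicator function of $P$, this reduction is the direct sum of a part on $P_U$ and a part on the complement. Hence
\begin{equation}\label{eq:LP}
L_P(\kappa)^\perp=L_P(\kappa^{-1}).
\end{equation}
These spaces are defined over $\Q(\kappa)$ and are complex conjugate. Taking $U=G$ and $\kappa=1$ settles the case of $E(1)$. For $E(\chi)$, the difficulty is that we may not be able to choose $\kappa$ to be $t$-invariant.

\textbf{Step 2}: An invariant family of characters.

Let $O\subset P$ be a $t$-invariant union of small disks around regular points, meeting every component of $P$. Let $F_0$ be the closed surface formed by $F\setminus\mathrm{int}\,P_w$ and the walls of $w$. Since $\zeta(\mathfrak h)=0$, the class $\zeta_w$ lifts to a $t$-invariant class in $H^1(F_0,O;\F_2)$ that defines $\chi$ on $P$. Its dual lies in $H_1(F_0\setminus O;\F_2)$. By Lemma~\ref{lem:duality}(2), it is the boundary of a $t$-invariant class $y\in H_2(G,F_0\setminus O;\F_2)$. Map $y$ to $H_2(G,(F\cup w)\setminus O;\F_2)$.

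Choose $U$ so that every component of $w_U$ covers its window with even degree. Then the transfer $H_1(w,P_w;\F_2)\to H_1(w_U,(P_w)_U;\F_2)$ vanishes. So the transfer of $y$ lifts to $H_2(U,(F\setminus O)_U;\F_2)$. Let $\mathcal K$ be the set of $\kappa\in H^1(U,O_U;\F_2)$ such that $\kappa\cap\mu$ is such a lift. It is nonempty by \eqref{eq:cap}, and it is invariant under $t$ and $G/U$. Each $\kappa\in\mathcal K$ restricts to $\chi$ on $(P_U,O_U)$, by taking boundaries. So $\kappa$ is a sign character with an isomorphism to $\chi$ on $P_U$.

Let $\Psi$ be the lattice of $\psi\in H^1(U,P_U;\Z_2)$ such that $\psi\cap\mu$ comes from $H_2(w_U,(P_w)_U;\Z_2)$, that is, from vertical annuli. Two elements of $\mathcal K$ differ by a mod $2$ class in $H^1(U,P_U)$ whose cap product with $\mu$ comes from vertical annuli. Both vertical annuli and spherical classes lift to $\Z_2$, so this difference is the reduction of an element of $\Psi$.

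Fix $\kappa_0\in\mathcal K$ and a basis $\psi_1,\dots,\psi_r$ of $\Psi$. Consider the family
\[
\kappa_s=\kappa_0\prod_i(1+s_i)^{\psi_i},
\]
parametrized by the $2$-adic open unit polydisk. Each member comes with an isomorphism to $\chi$ on $P_U$. The family contains $\mathcal K$, at points with $s_i\in\{0,-2\}$. So it is preserved by $t$, by $G/U$, and by inversion.

\textbf{Step 3}: The Lagrangian is generically constant.

Work over the fraction field of $\Z_2[[s_1,\dots,s_r]]$. Since $U$ is finitely presented, the generic space $L_P(\kappa_s)$ specializes to $L_P(\kappa)$ outside a proper Zariski closed set. Characters of finite order are Zariski dense, so \eqref{eq:LP} holds generically.

Let $a$ and $b$ be cocycles on $(U,(F\setminus\mathrm{int}\,P)_U)$ with coefficients $\kappa_s$ and $\kappa_s^{-1}$. Put $D_i=(1+s_i)\partial/\partial s_i$. Differentiating the cocycle equation gives $\delta(D_ia)=\pm\psi_i\cup a$. So $D_ia$ is a cocycle on $P_U$, and by Stokes' theorem
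\[
\int_{P_U}D_ia\cup b=\pm\langle a\cup b,\psi_i\cap\mu\rangle.
\]
The right side is zero: $\psi_i\cap\mu$ consists of annuli on whose boundary both $a$ and $b$ vanish. By \eqref{eq:LP}, every $D_i$ preserves $L_P(\kappa_s)$. So this space is spanned by a constant subspace $L_\infty$ of $E_U(\chi)$.

The space $L_\infty$ is invariant under $t$ and $G/U$, because the family is. It equals both $L_P(\kappa)$ and $L_P(\kappa^{-1})$ for a generic $\kappa$ of finite order. So it is defined over a number field, is fixed by complex conjugation, and is Lagrangian. Its $G/U$-invariant part is the required Lagrangian in $E(\chi)$.
\end{proof}

\section{Construction of the handlebody}\label{sec:proof}
\subsection{Flipped walls}
We now work modulo $t$. The $t$-orbits of blocks and walls form an oriented forest $\cB/t$. The mapping torus of an edge $e$ is $T^2\times I$, unless some power of $t$ exchanges the ends of one of its walls. In that case we call $e$ \textit{flipped}, and its mapping torus is the twisted $I$-bundle $\mathbf K$ over the Klein bottle.

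Suppose a flipped edge $e$ is adjacent to an orbit $v$ of non-windows. In $M_v$, the base of $\mathbf K$ is a disk with two cone points of order $2$. The fiber $\mathfrak h$ and a curve of $e$ form a basis for the homology of $\partial\mathbf K$. So $\vartheta$ vanishes on the boundary of the disk, and $e$ has exactly $n_v$ curves.

For a vertex $v$, let $P_v^+\subset M_v$ be the complement of the incoming edges. By Proposition~\ref{prop:tree}(3), it is connected, and each unflipped outgoing edge separates it. If $v$ is not an orbit of windows, the base of $P_v^+$ is planar, since $t$ has no invariants in $H_1(F;\Q)$.

Call a flipped edge \textit{essential} if its tail is an orbit of windows or, recursively, if its tail has an essential incoming edge.

\begin{Lem}\label{lem:corner}
Let $v$ be an orbit of non-windows with an essential incoming edge $e$ and no flipped outgoing edge. Then the base of $P_v^+$ has a cone point of order $2$.
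\end{Lem}
\begin{proof}
There is a chain of flipped edges $e=e_0,\dots,e_k$, each incoming at the tail of the previous one, whose last tail is an orbit $w$ of windows and whose other tails are not. All these edges have the same number of curves.

The stabilizer of a component of $\cD$ acts on that tree as a finite group without inversions. So it fixes a vertex, which we call the root; choose the roots equivariantly. For a flipped edge, some power of $t$ exchanges the outer branches, so the root lies in the middle. Hence flipped edges point toward the root. The outer branches belonging to $e$ are therefore disjoint and are permuted transitively by $t$, one for each $\tau$-orbit of curves of $e$. Together they contain $P_w$.

By Proposition~\ref{prop:product}, $P_w$ has as many $\tau$-orbits of components as $e_k$, and hence $e$, has $\tau$-orbits of curves. So each outer branch of $e$ contains exactly one of them. Since $\tau$-orbits have odd size, Proposition~\ref{prop:zeta}(2) shows that $\zeta_w=1$ on the curves of $e$. The outer branches of any other flipped incoming edge at $v$ miss $w$, so $\zeta_w=0$ on its curves.

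Extend $\zeta_w$ to the mapping torus, and let $\zeta$ be its restriction to $M_v$. In $\mathbf K$ the fiber $\mathfrak h$ is a square, so $\zeta(\mathfrak h)=0$ and $\zeta$ descends to the base orbifold. The values of $\zeta$ on the boundary circles and cone points of the planar base of $P_v^+$ add up to zero. The two circles of an unflipped edge cancel, since $\zeta$ extends over it. The flipped edges contribute $1$ in total. The cone points of order greater than $2$ cancel by Proposition~\ref{prop:cone}. So there is a cone point of order $2$.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:monodromy}]
The mapping torus of $t$ on $F$ is the union of the mapping tori of the $P_v$. We repeatedly choose a sink $v$ among the remaining vertices of $\cB/t$, and compress the part of the fibered manifold belonging to $v$, rel boundary, to a union of \textit{fillings}, one for each incoming edge. We then delete $v$. The fillings are as follows:
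\begin{itemize}
\item An unflipped edge is filled by $T^2\times I$, and an essential edge by $\mathbf K$, in each case attached as the mapping torus of the edge is.
\item A flipped edge that is not essential is filled either by $\mathbf K$ in this way, or by a solid torus whose meridian is a curve of the edge.
\end{itemize}
We do not prescribe how the fibration extends over a filling.

When $v$ becomes a sink, its outgoing edges have been filled. So the part belonging to $v$ is $P_v^+$, except that some copies of $\mathbf K$ may have been replaced by solid tori. The outgoing copies of $T^2\times I$ separate, so different extensions of the fibration over them are isotopic, and we may take the original one.

\textbf{Case 1}: $v$ is an orbit of windows.

By Proposition~\ref{prop:product}, each of these windows is a product with at least one outgoing wall. If the outgoing edge is flipped then it is essential, so it has been filled by $\mathbf K$. The windows themselves form an equivariant compression body. Its exterior boundary is the union of $P_v$ and the outgoing walls, and its interior boundary is the union of the incoming walls. This gives the fillings.

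\textbf{Case 2}: $v$ is not an orbit of windows.

The Seifert fibration extends over the solid tori with regular cores. So our part is Seifert fibered over a connected planar orbifold. A simple closed curve in the base lifts to an invariant multicurve in the surface fiber. Compressing this multicurve cuts the base along the curve, and caps each side by a disk with a cone point whose order is the order of $\vartheta$ on the curve. We compress along four kinds of curves.

First, by Proposition~\ref{prop:cone} with $\zeta=0$, the cone points of order greater than $2$ come in pairs with opposite values of $\vartheta$. A curve around a pair cuts off a component whose surface fibers are spheres, which we discard. It creates no new cone point.

Second, the two boundary circles of an unflipped incoming edge have opposite values of $\vartheta$. A curve around them cuts off a copy of $T^2\times I$. This identifies the two tori by an orientation-reversing map preserving $\mathfrak h$ and $\xi$. Such a map is unique up to isotopy, so it agrees with the identification given by the edge.

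Third, for a flipped incoming edge that is not essential, a curve parallel to its boundary circle cuts off the required solid torus.

Fourth, suppose there is an essential incoming edge. Then the base has a cone point of order $2$. Indeed, a flipped outgoing edge would be essential and would have been filled by $\mathbf K$, and otherwise Lemma~\ref{lem:corner} applies. Take a curve around this cone point and the boundary circle of the edge. It cuts off a disk with two cone points of order $2$. This is a copy of $\mathbf K$, attached with the same fiber and the same null-homologous slope as the edge, and hence in the same way. The other side acquires a new cone point of order $2$, so we can repeat this for every essential incoming edge.

What remains has base a sphere with cone points of order $2$. Their number is even, since the values of $\vartheta$ add up to zero. We remove them in pairs as in the first step. This completes Case 2.

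Once all vertices are deleted, nothing is left. So the original $\phi$ compresses to the empty surface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The exterior of a locally flat slice disk is a homology circle. Its boundary is the $0$-surgery on $K$, which is the mapping torus of the closed monodromy. By Theorem~\ref{thm:monodromy}, the closed monodromy extends over a handlebody.

We finish as in \cite{CG}. The mapping torus of the extension is a smooth homology circle built from handles of index at most $2$, and the group of its boundary surjects onto its own. Attach a $2$-handle along the core of the surgery, framed so that the new boundary is $S^3$. The result is a homotopy $4$-ball, in which the cocore is a strongly homotopy-ribbon disk for $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Write $-K$ for the reversed mirror image of $K$.

(1) If $K_1,K_2$ are topologically concordant, then $(-K_1)\#K_2$ is strongly homotopy-ribbon by Theorem~\ref{thm:main}. So $K=K_1\#(-K_1)\#K_2$ is an upper bound for both knots. The converse follows from \cite{Fre}.

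(2) By \cite[Corollary~1.11]{AR}, a fibered knot has finitely many $\le_h$-predecessors, and there is an algorithm to list them. They are all fibered. Check whether the unknot is a predecessor of $(-K_1)\#K_2$.

(3), (4) We follow the proof of \cite[Corollary~1.14]{AR}. By finiteness, every fibered knot is topologically concordant to a minimal one. The prime summands of a minimal knot are minimal, and no two of them form a pair $J,-J$. By \cite[Theorem~1.13]{AR}, if a connected sum of minimal prime fibered knots is strongly homotopy-ribbon, then its summands can be matched in such pairs.

If $K_1,K_2$ are minimal and topologically concordant, apply this to $(-K_1)\#K_2$ to get $K_1=K_2$. If $K$ is minimal and $mK$ is topologically slice for some $m>0$, apply it to $mK$. Then every prime summand $J$ of $K$ satisfies $J=-J$, so $K=-K$.
\end{proof}

\begin{thebibliography}{DKMPS24}
\bibitem[AB68]{AB} M. F. Atiyah and R. Bott, \textit{A Lefschetz fixed point formula for elliptic complexes. II. Applications}, Ann. of Math. \textbf{88} (1968).
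\bibitem[AR26]{AR} I. Agol and Q. Ren, \textit{Ribbon concordance of fibered knots and compressions of surface homeomorphisms}, arXiv:2603.10884.
\bibitem[Bak16]{Bak} K. L. Baker, \textit{A note on the concordance of fibered knots}, J. Topol. \textbf{9} (2016).
\bibitem[Beh06]{Beh} J. Behrstock, \textit{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006).
\bibitem[Bon83]{Bon} F. Bonahon, \textit{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983).
\bibitem[Bow93]{Bow} B. H. Bowditch, \textit{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. \textbf{113} (1993).
\bibitem[CG83]{CG} A. J. Casson and C. McA. Gordon, \textit{A loop theorem for duality spaces and fibred ribbon knots}, Invent. Math. \textbf{74} (1983).
\bibitem[CL85]{CL} A. J. Casson and D. D. Long, \textit{Algorithmic compression of surface automorphisms}, Invent. Math. \textbf{81} (1985).
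\bibitem[CM04]{CM} R. D. Canary and D. McCullough, \textit{Homotopy equivalences of $3$-manifolds and deformation theory of Kleinian groups}, Mem. Amer. Math. Soc. \textbf{172} (2004).
\bibitem[COT03]{COT} T. D. Cochran, K. E. Orr and P. Teichner, \textit{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. \textbf{157} (2003).
\bibitem[Cou50]{Cou} R. Courant, \textit{Dirichlet's principle, conformal mapping, and minimal surfaces}, Interscience, 1950.
\bibitem[Cri00]{Cri} J. Crisp, \textit{The decomposition of $3$-dimensional Poincar\'e complexes}, Comment. Math. Helv. \textbf{75} (2000).
\bibitem[DKMPS24]{DKMPS} I. Dai, S. Kang, A. Mallick, J. Park and M. Stoffregen, \textit{The $(2,1)$-cable of the figure-eight knot is not smoothly slice}, Invent. Math. \textbf{238} (2024).
\bibitem[EE82]{EE} A. L. Edmonds and J. H. Ewing, \textit{Remarks on the cobordism group of surface diffeomorphisms}, Math. Ann. \textbf{259} (1982).
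\bibitem[Fre82]{Fre} M. H. Freedman, \textit{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).
\bibitem[Hem76]{Hem} J. Hempel, \textit{$3$-manifolds}, Ann. of Math. Studies \textbf{86}, Princeton, 1976.
\bibitem[Hug70]{Hug} I. Hughes, \textit{Division rings of fractions for group rings}, Comm. Pure Appl. Math. \textbf{23} (1970).
\bibitem[JL20]{JL} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, \textit{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020).
\bibitem[Joh79]{Joh} K. Johannson, \textit{Homotopy equivalences of $3$-manifolds with boundaries}, Lecture Notes in Math. \textbf{761}, Springer, 1979.
\bibitem[JS79]{JS} W. Jaco and P. B. Shalen, \textit{Seifert fibered spaces in $3$-manifolds}, Mem. Amer. Math. Soc. \textbf{21} (1979).
\bibitem[KPT25]{KPT} S. Kang, J. Park and M. Taniguchi, \textit{Smooth concordance of cables of the figure-eight knot}, arXiv:2505.03720.
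\bibitem[L\"uc02]{Luck} W. L\"uck, \textit{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem[Mil68]{Mil} J. Milnor, \textit{Infinite cyclic coverings}, in Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.
\bibitem[Min12]{Min} I. Mineyev, \textit{Submultiplicativity and the Hanna Neumann conjecture}, Ann. of Math. \textbf{175} (2012).
\bibitem[Miy94]{Miy} K. Miyazaki, \textit{Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. \textbf{341} (1994).
\bibitem[Mor84]{Mor} J. W. Morgan, \textit{On Thurston's uniformization theorem for three-dimensional manifolds}, in The Smith Conjecture, Academic Press, 1984.
\bibitem[Oka81]{Oka} T. Okada, \textit{On an extension of a theorem of S. Chowla}, Acta Arith. \textbf{38} (1981).
\end{thebibliography}

\end{document}
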